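\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\def\co{\colon\thinspace}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\U{\mathcal U}
\def\HH{\mathcal H}
\def\NN{\mathcal N}
\def\Hom{\mathrm{Hom}}
\def\Ext{\mathrm{Ext}}
\def\Mod{\mathrm{Mod}}
\def\df{\mathrm{def}}
\def\wh{\widehat}

\begin{document}

\title[The rank of limit groups]{The Cantor--Bendixson rank of limit groups over hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be an arbitrary hyperbolic group. We prove that the space of $n$--generated $\Gamma$--limit groups has finite Cantor--Bendixson rank, at most a constant times $n^3$. We do not assume that $\Gamma$ is linear or virtually torsion-free. The dimension of a representation variety is replaced by von Neumann dimensions of spaces of cocycles. We deduce a conjecture of Fujiwara and Sela in full: the growth rates of any non-elementary hyperbolic group, and of any non-elementary limit group over a hyperbolic group, form a set of order type $\omega^\omega$.
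\end{abstract}

\maketitle

Let $\Gamma$ be a hyperbolic group and let $F_n$ be free of rank $n$. In the compact space of normal subgroups of $F_n$, let $X_n(\Gamma)$ be the closure of the set of kernels of homomorphisms $F_n\to\Gamma$. The groups $F_n/K$ with $K\in X_n(\Gamma)$ are the $n$--generated \emph{$\Gamma$--limit groups}. They correspond to the irreducible subvarieties of $\Gamma^n$ defined without coefficients. Their theory is due to Sela \cite{Se} for torsion-free $\Gamma$ and to Reinfeldt--Weidmann \cite{RW} in general. It shows that descending chains of varieties terminate, but it does not provide a finite notion of dimension.

When $\Gamma$ is linear, a dimension can be borrowed from the ambient algebraic group. In this way Ould Houcine proved that $X_n(\Gamma)$ has finite Cantor--Bendixson rank \cite{OH}, and Louder bounded the lengths of strict resolutions over free groups \cite{Lo1}. However, hyperbolic groups need not be linear \cite{Ka}. By the recent preprint \cite{OAI} they need not be residually finite, and so, by \cite{KW}, they need not be virtually torsion-free. Our main theorem applies to all of them.

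\begin{theorem}\label{t:main}
For every hyperbolic group $\Gamma$ there is a constant $C$ such that, for all $n\geq1$, the $r$th Cantor--Bendixson derivative of $X_n(\Gamma)$ is empty when $r\geq Cn^3$.
\end{theorem}

For a finitely generated group $L$, let $\xi(L)\subset\mathbb R$ be the set of exponential growth rates of $L$ with respect to all its finite generating sets. Fujiwara and Sela \cite{FS} proved that if $\Gamma$ is non-elementary then $\xi(\Gamma)$ is well-ordered, of order type at least $\omega^\omega$. They proved that the order type is exactly $\omega^\omega$ for non-abelian limit groups over free groups, as it is for the volumes of hyperbolic $3$--manifolds. They conjectured the following statement \cite[\S4]{FS}.

\begin{theorem}\label{t:growth}
Let $L$ be a limit group over a hyperbolic group $\Gamma$, and suppose that $L$ is not virtually abelian. Then $\xi(L)$ has order type $\omega^\omega$. In particular, this holds for every non-elementary hyperbolic group.
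\end{theorem}

The proof in \cite{FS} over free groups uses Louder's bound on the lengths of arbitrary chains of epimorphisms of limit groups \cite{Lo2}, known as the Krull dimension. We neither prove nor need such a bound over $\Gamma$. We do obtain one for strict resolutions. Here we call an epimorphism $\lambda\co L\to L'$ \emph{strict} if, for every finite subset of $L$, there is an automorphism $\alpha$ of $L$ such that $\lambda\alpha$ is injective on that subset.

\begin{corollary}\label{c:strict}
A chain of proper strict epimorphisms of $n$--generated $\Gamma$--limit groups has length less than $Cn^3$.
\end{corollary}

The paper is organized as follows. Section \ref{s:example} explains the strategy and its debts to earlier work, and Section \ref{s:prelim} states the results that we quote. In Section \ref{s:res} we decompose a $\Gamma$--limit group along a hierarchy whose non-elementary terminal groups, the \emph{leaves}, are subgroups of $\Gamma$. In Section \ref{s:count} we bound the number of leaves. In Section \ref{s:neutral} we define an Euler characteristic $\kappa$ relative to the leaves, and study the maps that preserve it. In Section \ref{s:quot} we show that a nearby proper quotient decreases either $\kappa$ or a second invariant $\beta$. The results above are deduced in Section \ref{s:proofs}.

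\section{A motivating example}\label{s:example}

We want a bounded invariant that drops by a definite amount whenever a limit group is replaced by a proper quotient very close to it.

\begin{example}
Let $\Gamma$ be an infinite torsion-free hyperbolic group with property (T), and let $\langle c\rangle$ be a maximal cyclic subgroup. Both $\Gamma*\Z$ and the double $D=\Gamma*_{\langle c\rangle}\Gamma$ are limits of quotients isomorphic to $\Gamma$. The first $\ell^2$--Betti number distinguishes $\Gamma*\Z$ from $\Gamma$, but it vanishes for both $D$ and $\Gamma$.

Now take coefficients in $\ell^2(B)$, where $B$ is an infinite quotient of $\Gamma$ of exponent $m$. The vectors fixed by $c$ form a subspace of von Neumann dimension at least $1/m$. Each non-zero one defines a cocycle on $D$, an infinitesimal Dehn twist, that does not descend to $\Gamma$.
\end{example}

The invariants $\kappa$ and $\beta$ are relative versions of these two dimensions. Two difficulties arise in general. First, we must show that a quotient which preserves $\kappa$ destroys a whole twist parameter. A cocycle that merely fails to descend could, for all we know, account for an arbitrarily small dimension. Second, a leaf may die in $B$ and so contribute to $\beta$. We must therefore bound the number of leaves independently of the depth of the hierarchy.

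Our hierarchies follow rigid vertex groups and their envelopes down a resolution, as in the work of Sela \cite{Se} and Groves--Wilton \cite{GW}. As the latter emphasize, these groups need not be finitely presented, and we use no presentations. Encoding Dehn twists by extensions of centralizers is standard; see \cite{CG}. Counting edges by von Neumann dimension goes back to Linnell \cite{Li}, and cocycles with values in affiliated operators were studied by Peterson--Thom \cite{PT}. Section \ref{s:neutral} combines equivariant folding \cite{BF} with a count over the fibres of a map to a tree, of a kind used for free groups in \cite{Lo2,LW}.

\section{Preliminaries}\label{s:prelim}

A group is \emph{elementary} if it is finitely generated and virtually abelian. Actions on graphs are without inversions. We call an edge \emph{finite} or \emph{infinite} according to its stabilizer, and we put $1/|A|=0$ when $A$ is infinite.

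\subsection{Hyperbolic groups and their limit groups}

By \cite[Theorem 1.1]{AMO}, $\Gamma$ embeds in a quotient of an infinite hyperbolic group with property (T), in such a way that the quotient is hyperbolic relative to $\Gamma$, and hence hyperbolic. Enlarging $\Gamma$ enlarges $X_n(\Gamma)$, so \emph{we assume from now on that $\Gamma$ is infinite and has property (T)}. Let $N$ bound the orders of its finite subgroups. The constants implicit in $O(\cdot)$ depend only on $\Gamma$.

\begin{theorem}\label{t:quotients}
There are positive integers $m$ and $p$ such that:
\begin{enumerate}
\item the subgroup $\Gamma^m$ generated by all $m$th powers is torsion-free \cite[Theorem A]{IO};
\item for every $c\in\Gamma$ of infinite order, the normal closure of $c^p$ is a free group \cite{De}, \cite[Theorem 8.7]{DGO}.
\end{enumerate}
\end{theorem}

\begin{theorem}[Reinfeldt--Weidmann \cite{RW}]\label{t:noeth}
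For $K\in X_n(\Gamma)$, the set of points that contain $K$ is a neighbourhood of $K$. There is no infinite descending chain of proper epimorphisms of $\Gamma$--limit groups. In a $\Gamma$--limit group, finite subgroups have order at most $N$, and every element $g$ of infinite order lies in a unique maximal virtually abelian subgroup $E(g)$, which is finitely generated.
\end{theorem}

An infinite elementary subgroup of $\Gamma$ meets $\Gamma^m$ in an infinite cyclic normal subgroup. Passing to limits, we have
\begin{equation}\label{e:E}
E(g)=\{x\mid xg^mx^{-1}=g^{\pm m}\}.
\end{equation}
Moreover, $E=E(g)$ is its own normalizer, and $E^m$ is free abelian of finite index in $E$. The group $E$ acts on $E^m$ through a \emph{sign} character $\epsilon\co E\to\{\pm1\}$, and elements of sign $-1$ have finite order. Distinct subgroups of the form $E(g)$ have finite intersection.

A \emph{family} for a $\Gamma$--limit group $L$ is an ultrafilter on $\Hom(L,\Gamma)$ such that each non-trivial element survives under almost every $\rho$. A subgroup $H\leq L$ is \emph{bounded} if, for almost every $\rho$, the restriction $\rho|_H$ is conjugate to one fixed homomorphism. That homomorphism is necessarily injective.

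\subsection{Splittings}

Let $v$ be a vertex of a graph of groups with fundamental group $G$. Suppose given $\alpha\in\mathrm{Aut}(G_v)$ and, for each edge $e$ leaving $v$, an element $a_e\in G_v$ such that $\alpha$ is conjugation by $a_e$ on $G_e$. These data define an automorphism of $G$, said to be \emph{supported at $v$}. It applies $\alpha$ to $G_v$, replaces each such $e$ by $a_ee$, and changes nothing else. The data at $v$ form a group, and automorphisms supported at different vertices commute in $\mathrm{Out}(G)$.

We use the shortening argument in the following form.

\begin{theorem}[Reinfeldt--Weidmann \cite{RW}]\label{t:short}
Let $G$ be a $\Gamma$--limit group, and let $G^1,\dots,G^q$ be the one-ended vertex groups of a maximal splitting of $G$ over finite subgroups. This splitting has a refinement $\Delta$, with elementary edge groups, whose vertices are divided into \emph{rigid} vertices, \emph{flexible} vertices and \emph{pivots} as follows.
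\begin{enumerate}
\item The stabilizer of a pivot is an infinite maximal elementary subgroup.
\item The stabilizer of a flexible vertex maps with finite kernel onto the fundamental group of a compact hyperbolic $2$--orbifold. The stabilizers of the infinite edges at this vertex are distinct maximal boundary subgroups.
\item Let $\Mod(G)$ be generated by the inner automorphisms and the automorphisms supported at pivots and flexible vertices. There are a finite set $\Sigma\subset G\smallsetminus1$ and finite sets of homomorphisms $G^j\to\Gamma$ with the following property. For every $\rho\co G\to\Gamma$ there is $\alpha\in\Mod(G)$ such that either $\rho\alpha$ kills an element of $\Sigma$, or its restriction to each $G^j$ is conjugate to one of the given homomorphisms.
\end{enumerate}
\end{theorem}

Here $\Delta$ is obtained by inserting the tree of cylinders of the JSJ decomposition of each $G^j$; see also \cite{GL}. A closed orbifold with no essential simple $1$--suborbifold has finite mapping class group, and we count it as rigid. Item (3) remains true for any subgroup of finite index in $\Mod(G)$, after enlarging the finite sets. It is therefore harmless that the modular automorphisms of $G^j$ may extend to $G$ only after passing to finite index.

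\begin{theorem}[Weidmann \cite{We}]\label{t:acyl}
Let an $n$--generated group act minimally on a tree in which pointwise stabilizers of segments of length $3$ have order at most $N$. After erasing the vertices of valence two whose group equals both incident edge groups, the quotient graph of groups has $O(n)$ edges.
\end{theorem}

\subsection{Dimensions and acyclic modules}\label{ss:dim}

Let $\U(\Lambda)$ be the algebra of operators affiliated with the von Neumann algebra of a countable group $\Lambda$; see \cite[Chapter 8]{Lu}. Its modules have a dimension that is additive on exact sequences, and $g-1$ is invertible in $\U(\Lambda)$ when $g$ has infinite order. Given a homomorphism $A\to\Lambda$, the cohomology groups $H^j(A;\U(\Lambda))$ are right $\U(\Lambda)$--modules. The dimension of $H^0$ is the reciprocal of the order of the image of $A$. If $A$ is $n$--generated then $\dim H^1-\dim H^0\leq n-1$. If $A$ embeds in $\Lambda$, the dimensions are the $\ell^2$--Betti numbers $b_j^{(2)}(A)$.

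Let $\Lambda$ act on a set $B$ with finitely many orbits and finite stabilizers, let $Z$ be a submodule of $\mathbb C[B]$, and let $P$ be the orthogonal projection onto the closure of $Z$ in $\ell^2(B)$. The image of the restriction map $\Hom_\Lambda(\mathbb C[B],\U(\Lambda))\to\Hom_\Lambda(Z,\U(\Lambda))$ has the same dimension as this closure, namely
\begin{equation}\label{e:trace}
\sum_{b\in\Lambda\backslash B}\|Pb\|^2/|\Lambda_b|.
\end{equation}

Now let $\Lambda$ be a subgroup of a $\Gamma$--limit group. A $\Q\Lambda$--module $V$ is \emph{fixed-point-free} if $g-1$ is injective on $V$ for every $g$ of infinite order, and \emph{acyclic} if every such $g-1$ is bijective. If $V$ is acyclic and $D$ is an elementary group with infinite image in $\Lambda$, then $H^*(D;V)=0$. Indeed, an abelian normal subgroup of finite index contains an element $g$ for which $g-1$ acts on its cohomology both as zero and invertibly.

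\begin{lemma}\label{l:hull}
Every fixed-point-free module embeds in an acyclic module.
\end{lemma}

\begin{proof}
Let $V$ be fixed-point-free and let $E\leq\Lambda$ be an infinite maximal elementary subgroup. Inverting the elements $z-1$, for $1\neq z\in E^m$, gives an $E$--module $V_E\supset V$. Let $V'$ be the pushout of $V\leftarrow\mathrm{Ind}_E^\Lambda V\to\mathrm{Ind}_E^\Lambda V_E$. Then $V\subset V'$ and $V'/V=\mathrm{Ind}_E^\Lambda(V_E/V)$.

An element $g$ of infinite order has only infinite orbits on $\Lambda/E$, apart from at most one fixed point. Hence, after conjugation, a vector of $V'$ fixed by $g$ either lies in $V$, or lies in $V_E$ with $g\in E$. In both cases it is zero, so $V'$ is fixed-point-free. Repeat this construction, using each $E$ infinitely often. In the union every $g^m-1$ is bijective, and hence so is its factor $g-1$.
\end{proof}

\section{Resolutions and hierarchies}\label{s:res}

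\subsection{Flows}

\begin{definition}
Let $G$ be a $\Gamma$--limit group and let $E$ be an infinite maximal elementary subgroup. Put $G_E=G*_E(\Z^k\rtimes E)$, where $E$ acts on $\Z^k$ by its sign. A \emph{flow} is a homomorphism $\phi\co G\to G_E$ that splits the retraction $G_E\to G$. The Bass--Serre tree of $G_E$, with $G$ acting through $\phi$, is the \emph{flow tree}. The cosets of $G$ are its \emph{ordinary} vertices, and the others are its \emph{pivots}.
\end{definition}

On the stabilizer of an ordinary vertex, $\phi$ is conjugation by an element of $G_E$. The stabilizer of a pivot is elementary. The edges at a pivot are indexed by $\Z^k$, and an element of sign $+1$ that fixes the pivot permutes them by a translation, which we call its \emph{exponent}.

The \emph{coarse tree} of $G$ is obtained from the tree of $\Delta$ by collapsing every infinite edge that has no flexible endpoint. We call its vertices \emph{ordinary} if they are not flexible. The flexible vertices of a coarse tree and the ordinary vertices of a flow tree share the following property.
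\begin{itemize}
\item[$(*)$] The stabilizers of two distinct infinite edges at the vertex generate a non-elementary group.
\end{itemize}

\begin{lemma}\label{l:flows}
There are finitely many flows on $G$, and a subgroup $\Mod^0(G)$ of finite index in $\Mod(G)$, with the following property. If $A\leq G$ fixes an ordinary vertex in the coarse tree and in each of the flow trees, then every element of $\Mod^0(G)$ restricts to a conjugation on $A$.
\end{lemma}

\begin{proof}
Consider a pivot of $\Delta$, with group $E$. The data $(\alpha,(a_e))$ for which $\alpha$ is trivial on $E/E^m$ and all $a_e\in E^m$ form a subgroup of finite index. Write $\alpha(x)=\chi(x)x$, and use additive notation in $E^m$. Such data are solutions of the integral linear equations
\[
\chi(xy)=\chi(x)+\epsilon(x)\chi(y)\quad(x,y\in E),\qquad
\chi(x)=(1-\epsilon(x))a_e\quad(x\in G_e).
\]
The solutions with values in $\Z$ form a free abelian group of some finite rank $k$. A basis gives a solution with values in $\Z^k$, of which every solution with values in $E^m$ is the image under a homomorphism $\Z^k\to E^m$. This universal solution defines a flow $\phi\co G\to G_E$, by the same recipe that defines the automorphisms. Each of our automorphisms equals $\sigma\phi$ for some retraction $\sigma\co G_E\to G$. It therefore restricts to a conjugation on the stabilizer of any ordinary vertex of the flow tree.

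Let $\Mod^0(G)$ be generated by these automorphisms, for all pivots, together with the inner automorphisms and those supported at flexible vertices. The last restrict to conjugations on ordinary vertex stabilizers of the coarse tree. So every generator restricts to a conjugation on $A$, and hence so does every product of generators.
\end{proof}

\subsection{Resolutions}

\begin{proposition}\label{p:res}
Let $L$ be a $\Gamma$--limit group with a family, and let $H_1,\dots,H_q$ be bounded subgroups. There are $\Gamma$--limit groups and epimorphisms
\[
L\leq G_1\stackrel{\lambda_1}{\to}G_2\to\cdots\stackrel{\lambda_{d-1}}{\to}G_d,
\]
and a coarse tree or flow tree $S_i$ for each $G_i$, with the properties below. We let $G_1$ act on $S_i$ through $\pi_i=\lambda_{i-1}\cdots\lambda_1$, and call a subgroup \emph{low} if it fixes an ordinary vertex in every $S_i$.
\begin{enumerate}
\item For almost every $\rho$ there are $\rho_i\co G_i\to\Gamma$ and $\alpha_i\in\mathrm{Aut}(G_i)$ such that $\rho_1|_L=\rho$ and $\rho_i=\rho_{i+1}\lambda_i\alpha_i$. The $\rho_i$ form a family for $G_i$.
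\item If $A\leq G_1$ fixes an ordinary vertex in each of $S_1,\dots,S_i$, then $\alpha_i$ restricts to a conjugation on $\pi_i(A)$.
\item Non-elementary low subgroups of $L$ are bounded.
\item Each $H_j$ is low.
\end{enumerate}
\end{proposition}

We call these data a \emph{resolution} of $L$. Put $\theta_i=\lambda_{i-1}\alpha_{i-1}\cdots\lambda_1\alpha_1$, so that $\rho_1=\rho_i\theta_i$. If $A$ fixes ordinary vertices in $S_1,\dots,S_{i-1}$, then by (2) the restrictions of $\theta_i$ and $\pi_i$ to $A$ are conjugate. In particular $\pi_i$ is injective on $A$.

\begin{proof}
Extend $\rho$ to the free product of $L$ with $q$ copies of $\Gamma$. On the $j$th copy, use an inner automorphism that carries the fixed embedding of $H_j$ to $\rho|_{H_j}$. Let $G_1$ be the quotient by the elements that are almost surely killed. It contains $L$, and $H_j$ lies in a copy of $\Gamma$. By Theorem \ref{t:noeth}, almost every extension factors through a map $\rho_1\co G_1\to\Gamma$.

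Suppose that we have reached a group $G$ with a family $\rho_G$. List the coarse tree and the flow trees of Lemma \ref{l:flows}, with identity maps between the corresponding copies of $G$. For each $\rho_G$, choose $\alpha\in\Mod^0(G)$ as in Theorem \ref{t:short}(3). If the second alternative holds almost surely, stop. Otherwise let the next group be the proper quotient of $G$ by the elements that $\rho_G\alpha$ almost surely kills, and let the next automorphism be $\alpha^{-1}$. By Theorem \ref{t:noeth}, item (1) holds and the process stops.

Item (2) follows from Lemma \ref{l:flows}. So does (3), because the image of a non-elementary low subgroup in the last group lies in one of its one-ended factors. Finally, each copy of $\Gamma$ has property (T), so it fixes a vertex of $S_i$. By induction $\pi_i$ is injective on it, so that vertex is neither flexible nor a pivot. This proves (4).
\end{proof}

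\subsection{The hierarchy}

A resolution determines a finite hierarchy of subgroups of $L$, called \emph{nodes}. The ordinary node of depth $0$ is $L$. A non-elementary ordinary node $R$ of depth $i-1<d$ is split by its action on its minimal subtree of $S_i$, which may be a point. The vertex stabilizers are the nodes of depth $i$, and they are called ordinary or flexible if their vertices are. They are finitely generated, since the edge stabilizers are elementary.

Elementary nodes are not split. A non-elementary flexible node is an orbifold group modulo a finite subgroup. We split it along an essential simple $1$--suborbifold if the orbifold is closed, and then split the non-elementary pieces as graphs of finite groups. The non-elementary ordinary nodes of depth $d$ are the \emph{leaves}. They are bounded, and every non-elementary low subgroup of $L$ lies in exactly one of them. Each leaf is its own normalizer.

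In every splitting in the hierarchy, each infinite edge has an endpoint that satisfies $(*)$. So segments of length $3$ have finite pointwise stabilizers. Unless the splitting comes from a flow tree, this endpoint may be taken to be fixed by no leaf.

\begin{lemma}\label{l:exponent}
Let $D\leq L$ be an infinite elementary subgroup. There is a cyclic or trivial subgroup $D_0\leq D^m$ such that every $g\in D^m\smallsetminus D_0$ fixes, for some $i$, ordinary vertices in $S_1,\dots,S_{i-1}$ and a pivot of $S_i$ with non-zero exponent.
\end{lemma}

\begin{proof}
Start with $A=D^m$, and consider the trees in turn as long as $A$ has rank at least two. Inductively, $A$ fixes ordinary vertices in the earlier trees, so $\pi_i$ is injective on it. It therefore fixes a vertex of $S_i$, which is not flexible. If that vertex is a pivot, replace $A$ by the kernel of the exponent, which fixes an adjacent ordinary vertex. A low abelian group has rank at most one, because the argument for Proposition \ref{p:res}(3) shows that one of higher rank would embed in $\Gamma$. Let $D_0$ be the final group.
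\end{proof}

\begin{definition}
A homomorphism $\rho\co L\to\Gamma$ is \emph{admissible} if:
\begin{enumerate}
\item the maps $\rho_i$ and $\alpha_i$ are defined, and $\rho_i(E)$ is infinite whenever $S_i$ is the tree of a flow along $E$;
\item on each leaf, $\rho$ is conjugate to the fixed embedding;
\item for each elementary node or edge group $D$ of the hierarchy, $\rho$ is injective on the finite subgroups of $D$, and if $D$ is infinite then $\rho(D)$ is infinite and $\rho$ is injective on $D_0$.
\end{enumerate}
\end{definition}

Up to conjugacy these are finitely many conditions, so almost every $\rho$ is admissible.

\subsection{Twisting cocycles}\label{ss:twist}

Let $\rho$ be admissible, and let $S_i$ be the tree of a flow $\phi\co G_i\to(G_i)_E$. Let $E_i\leq\Gamma$ be the maximal elementary subgroup that contains $\rho_i(E)$, and put $M_i=\mathrm{Ind}_{E_i}^\Gamma\Z^k$, where $E_i$ acts by its sign. This is a direct sum of copies of $\Z^k$, one for each conjugate of $E_i$, which we call the \emph{summands}. Extend $\rho_i$ to a homomorphism $(G_i)_E\to M_i\rtimes\Gamma$ that takes $\Z^k$ to the base summand. Composing with $\phi\theta_i$ gives a homomorphism
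\[
(z_i,\rho)\co L\to M_i\rtimes\Gamma .
\]
The image of an element $g$ as in Lemma \ref{l:exponent} is conjugate to $(t,x)$, where $t$ is a non-zero vector of the base summand and $x\in E_i$ has sign $+1$.

In the affine action of $(G_i)_E$ on $M_i$, the group $G_i$ fixes $0$. So there is an equivariant map from the ordinary vertices of $S_i$ to $M_i$. Two distinct neighbours of a pivot have images that differ by a non-zero vector, their \emph{displacement}. It lies in a summand that depends only on the pivot.

\section{Counting leaves}\label{s:count}

\begin{theorem}\label{t:leaves}
If $L$ is $n$--generated, then any resolution of $L$ has $O(n^2)$ conjugacy classes of leaves.
\end{theorem}

We may assume that $L$ is neither elementary nor a leaf. All counts are up to conjugacy. Call a non-elementary node \emph{small} if it is flexible, or is a virtually free leaf, or has only elementary vertex groups in its splitting. In this section we do not split small nodes.

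The first $\ell^2$--Betti number of a small node is bounded below by a positive constant. For a flexible node it is at least $1/84N$. For the others it is a multiple of $1/N!$, and it is positive because the node has infinitely many ends. (In the third case, a connected subgraph with infinite edges carries an elementary group.)

For each remaining node $R$ with a non-trivial splitting, choose a spanning forest of the quotient graph with exactly one non-elementary vertex group in each component. If $R_v$ is elementary, let $e_v$ be the edge of the forest that leads from $v$ towards that vertex. A \emph{weight} $\mu$ assigns a non-negative number to each edge group and elementary vertex group, with $\mu(R_e)\geq\mu(R_v)$ when $e$ is incident at $v$. Then
\begin{equation}\label{e:share}
\sum_e\mu(R_e)-\sum_{v}\mu(R_v)=\sum_{e\text{ not in the forest}}\mu(R_e)+\sum_{v}\bigl(\mu(R_{e_v})-\mu(R_v)\bigr),
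\end{equation}
where $v$ ranges over the vertices with elementary group. Every term on the right is non-negative.

Each leaf $H$ is a vertex group of one of these splittings. Let $T_H$ be its component of the forest. The \emph{share} of $H$ is the sum of the terms on the right for the vertices of $T_H$, together with half the term of an edge outside the forest for each of its ends in $T_H$.

\begin{lemma}\label{l:typical}
There are $O(n)$ small nodes. For all but $O(n)$ leaves $H$, the splitting containing $H$ comes from a flow tree, and every edge that meets $T_H$ is infinite.
\end{lemma}

\begin{proof}
Use the weight $\mu(D)=1/|D|$. The quantity $b_1^{(2)}-b_0^{(2)}$ is additive over splittings with elementary edge groups, equals $-\mu(D)$ on an elementary group $D$, and is at most $n-1$ on $L$. So the shares of the leaves and the first $\ell^2$--Betti numbers of the small nodes sum to at most $n-1$. This gives the first assertion.

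Suppose that a finite edge meets $T_H$ and that the share of $H$ is zero. Then that edge is $e_v$ for some $v$, and $R_v=R_{e_v}$. By minimality there is another edge at $v$. It is again finite, and we can continue for ever, which is absurd. Shares are multiples of $1/2N!$, so a finite edge meets $T_H$ for only $O(n)$ leaves.

Suppose now that all edges meeting $T_H$ are infinite. By minimality, no vertex of $T_H$ with elementary group satisfies $(*)$. If the tree is coarse, it follows that $H$ is joined by an infinite edge to a non-elementary flexible node $Q$. This node has a subgroup of index at most $N!$ that is the fundamental group of a compact surface with boundary. So it has at most $3N!\,b_1^{(2)}(Q)$ conjugacy classes of maximal boundary subgroups. Summing over $Q$, there are $O(n)$ such leaves.
\end{proof}

Call the remaining leaves \emph{typical}. For a typical leaf, the last paragraph shows that $T_H$ is a star whose outer vertices are pivots. Choose an edge $e_H$ at $H$, with stabilizer $C_H$. Given an admissible $\rho$, the \emph{type} of $H$ is the conjugacy class of the maximal elementary subgroup of $\Gamma$ that contains $\rho(C_H)$. Theorem \ref{t:leaves} follows from the next two lemmas.

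\begin{lemma}
There are $O(n)$ typical leaves of each type.
\end{lemma}

\begin{proof}
Let $c$ generate a subgroup of index at most $2N$ in a group of the given type. Let $\bar\Gamma$ be the quotient of $\Gamma$ by the normal closure of $c^p$. The kernel is free, so finite subgroups embed in $\bar\Gamma$ and sign characters descend. Let $\bar M_i$ be the $\bar\Gamma$--module induced from $\Z^k$ over the image of $E_i$. The twisting cocycles give a homomorphism
\[
L\to\Lambda=\Bigl(\bigoplus_i\bar M_i\Bigr)\rtimes\bar\Gamma .
\]
By Lemma \ref{l:exponent}, an elementary subgroup that is not virtually cyclic has infinite image in $\Lambda$. The image of $C_H$, for $H$ of the given type, has order at most $J=2Np$, because $C_H$ is low and so maps into a conjugate of $\bar\Gamma$.

Take coefficients in $\U(\Lambda)$. For $A\leq L$, let $H^1_\circ(A)\subset H^1(A)$ consist of the classes that vanish on every low subgroup of $A$, and put $\eta(A)=\dim H^1_\circ(A)-\dim H^0(A)$. Low subgroups are elliptic in our splittings, so the Mayer--Vietoris sequence remains exact as far as $\bigoplus_eH^1_\circ(R_e)$. Hence
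\[
\eta(R)\geq\sum_v\eta(R_v)-\sum_e\eta(R_e).
\]

For an elementary group $D$ of the hierarchy, put $\mu(D)=-\eta(D)$. If $D$ is finite, or is virtually cyclic with an infinite low subgroup, then $H^1_\circ(D)=0$, and $\mu(D)$ is the reciprocal of the order of its image. If $D$ is any other virtually cyclic group then $\mu(D)$ is its rational Euler characteristic, which is zero. In the remaining case $D$ has infinite image, and again $\mu(D)=0$. It follows that $\mu$ is a weight.

A leaf that is not virtually free has infinite image in $\bar\Gamma$, so has $\eta\geq0$. Small nodes have $\eta\geq-1$. Since $\eta(L)\leq n-1$, Lemma \ref{l:typical} and \eqref{e:share} show that the shares of the leaves sum to $O(n)$.

It remains to bound from below the share of a typical leaf $H$ of the given type. We have $\mu(C_H)\geq1/J$. If $e_H$ is not in the forest, the share is at least $1/2J$. Otherwise $e_H=e_v$ for a pivot $v$. If $\mu(R_v)<\mu(C_H)$, the difference is at least $1/J(J+1)$. If they are equal and there is another edge at $v$, then that edge is not in the forest, and the share is at least $1/2J$.

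There is no other case. Indeed, suppose that they are equal and $v$ has valence one. Then $R_v$ is virtually cyclic, so its elements of sign $+1$ have exponent zero and lie in $C_H$. By minimality $R_v\neq C_H$, so $C_H$ is the kernel of the sign and has index two. Since the sign descends, $\mu(C_H)=2\mu(R_v)$, a contradiction.
\end{proof}

\begin{lemma}
For almost every $\rho$, there are $O(n)$ types.
\end{lemma}

\begin{proof}
Let $Z$ be the direct sum of the lattices $\Z^k$ of all the flows in the resolution. Form $\wh\Gamma$ by amalgamating $\Gamma$ with a copy of $Z\rtimes E'$ along $E'$, for one representative $E'$ of each type. Its Bass--Serre tree $\wh S$ has ordinary vertices, which satisfy $(*)$, and one orbit of pivots for each type. An element of infinite order fixes at most one pivot, and if it fixes one then so does every elementary subgroup that contains it. Let $\wh\Gamma_i$ be generated by $\Gamma$ and the lattices of the flows with index at least $i$.

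We define $\psi_i\co G_i\to\wh\Gamma_i$, lifting $\rho_i$, by descending induction. Put $\psi_d'=\rho_d$ and $\psi_i'=\psi_{i+1}\lambda_i\alpha_i$. Suppose that $S_i$ is the tree of a flow $\phi$ along $E$, and that $\psi_i'(E)$ fixes a pivot $\wh w$. This pivot lies in the Bass--Serre tree of $\wh\Gamma_{i+1}$. Extend $\psi_i'$ to $(G_i)_E$ by sending $\Z^k$ to its copy in the stabilizer of $\wh w$, and put $\psi_i=\psi_i'\phi$. In all other cases put $\psi_i=\psi_i'$. On an ordinary node of depth $i-1$, the map $\psi_1$ is conjugate to $\psi_i\pi_i$. On a leaf, every $\psi_i'\pi_i$ is conjugate to $\rho$.

Let $H$ be a typical leaf, arising in the splitting of $R$ along $S_i$, and let $v$ be its vertex. By minimality there is $g\in R$ such that $[v,gv]$ begins with $e_H$. Conjugate in $(G_i)_E$ so that $e_H$ becomes the base edge. Then $\phi\pi_i(g)$ becomes a word
\[
t_1g_1\cdots t_jg_j,\qquad 0\neq t_l\in\Z^k,\quad g_l\in G_i,\quad g_l\notin E\text{ for }l<j.
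\]
By \eqref{e:E}, for almost every $\rho$ we have $\rho_i(g_l)\notin E_i$ for $l<j$. We assume this for each of the finitely many $H$.

The image of $H$ under $\psi_i'$ fixes a unique vertex $\wh v$, which is ordinary. The image of $C_H$ fixes an adjacent pivot $\wh w$, whose type is that of $H$. So $\psi_i'(E)$ fixes $\wh w$, and $\psi_i=\psi_i'\phi$. For $l<j$ the element $\psi_i'(g_l)$ moves $\wh w$ within the tree of $\wh\Gamma_{i+1}$. Each $t_l$ moves every edge of that tree at $\wh w$ out of it. The word above therefore describes a path without backtracking from $\wh v$ to its translate by the image of $g$, and this path passes through $\wh w$.

Thus the minimal subtree of $\psi_1(L)$ contains a pivot of each type with infinite stabilizer. After erasing vertices as in Theorem \ref{t:acyl}, each edge contains at most one of these pivots in its interior, by $(*)$. That theorem now gives the bound.
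\end{proof}

\section{Neutral graphs}\label{s:neutral}

Fix a $\Gamma$--limit group $L$ with a resolution, and put $\U=\U(L)$.

\subsection{Cohomology relative to the leaves}

For $A\leq L$, let $\HH_A$ be the set of leaves $H$ such that $A\cap H$ is non-elementary. Let $\Lambda\leq L$. By a \emph{$\Lambda$--complex} we mean a cell complex $Y$ with a cocompact action of $\Lambda$, whose vertex stabilizers are finitely generated and whose other cell stabilizers are elementary. Put
\[
\HH_Y=\{(y,H)\mid y\text{ a vertex},\ H\in\HH_{\Lambda_y}\}.
\]
We write $H^*(Y,\HH;V)$ for the $\Lambda$--equivariant (Borel) cohomology of $Y$ relative to the map $\HH_Y\to Y$. It is functorial and satisfies excision. If $Y=\Lambda/A$, we write $H^*(A,\HH;V)$; this is the usual cohomology of $A$ relative to its intersections with the leaves in $\HH_A$. Put
\[
\kappa(Y)=\dim H^1(Y,\HH;\U)-\dim H^0(Y,\HH;\U),
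\]
and $\kappa(A)=\kappa(\Lambda/A)$.

\begin{lemma}\label{l:kappa}
For a $\Lambda$--graph $\Theta$, we have $H^j(\Theta,\HH;\U)=0$ for $j\geq2$, and
\[
\kappa(\Theta)=\sum_v\kappa(\Lambda_v)-\sum_e\kappa(\Lambda_e)\in\tfrac1{N!}\Z,
\]
the sums being over orbits. If $A$ is $n$--generated then $-1\leq\kappa(A)\leq n-1$.
\end{lemma}

\begin{proof}
If $A$ is elementary or lies in a leaf, its relative cohomology vanishes in positive degrees and $\kappa(A)=-1/|A|$. By the Mayer--Vietoris sequence, the first statement holds for a graph as soon as it holds for its vertex stabilizers. A finitely generated subgroup $A$ of a node acts cocompactly on a subtree $S_A$ of the tree of that node. The map from $S_A$ to a point is bijective on $\HH$, so it is an isomorphism on cohomology. The first statement follows by induction up the hierarchy. For the second, $H^1(A,\HH;\U)$ embeds in $H^1(A;\U)$, since an infinite group fixes no non-zero vector of $\U$.
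\end{proof}

The \emph{defect} of a $\Lambda$--graph is $\df(\Theta)=\kappa(\Theta)-\kappa(\pi_0\Theta)$, where $\pi_0\Theta$ is the $\Lambda$--set of components. If the edges of $\Theta$ are finite, let $\delta(\Theta)$ be the von Neumann dimension of the closure of its space of $1$--cycles in $\ell^2(\text{edges})$.

\begin{lemma}\label{l:defect}
We have $\df(\Theta)\geq0$. If the edges are finite then $\df(\Theta)\geq\delta(\Theta)$, with equality if the stabilizers of the components are elementary.
\end{lemma}

\begin{proof}
The map $\Theta\to\pi_0\Theta$ is an isomorphism on $H^0$. In absolute equivariant cohomology there is an exact sequence
\[
0\to H^1(\pi_0\Theta;\U)\to H^1(\Theta;\U)\to\Hom_\Lambda(H_1(\Theta),\U),
\]
and the relative groups embed in the absolute ones. This proves the first claim. Equivariant $1$--cochains on $\Theta$ define relative classes, and by \S\ref{ss:dim} their image on the right has dimension $\delta(\Theta)$. In the elementary case these classes are all of $H^1(\Theta;\U)$, and $H^1(\pi_0\Theta;\U)=0$.
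\end{proof}

\subsection{The case of equality}

\begin{definition}
A $\Lambda$--graph is \emph{neutral} if its defect is zero. An equivariant map $Y\to Y'$ is an \emph{equivalence} if $\HH_Y\to\HH_{Y'}$ is onto, and the map is an isomorphism on $H^*(-,\HH;V)$ for every acyclic $\Lambda$--module $V$.
\end{definition}

The point of the next theorem is that an acyclic module need not have any dimension theory.

\begin{theorem}\label{t:neutral}
If $\Theta$ is neutral then $\Theta\to\pi_0\Theta$ is an equivalence.
\end{theorem}

\begin{proof}
We use two reductions throughout.
\begin{itemize}
\item[(i)] Let $\Theta'\subset\Theta$ be an invariant subgraph containing all the vertices, and let $\Theta/\Theta'$ be obtained by collapsing each of its components. Then $\df(\Theta)=\df(\Theta')+\df(\Theta/\Theta')$, so both are neutral. By excision, the theorem for them implies the theorem for $\Theta$.
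\item[(ii)] We may add or delete orbits of vertices and edges with infinite elementary stabilizers, provided that $\pi_0\Theta$ is unchanged. This alters neither $\HH_\Theta$ nor the cohomology with acyclic coefficients, and in particular not $\kappa$.
\end{itemize}
By (i), it suffices to treat graphs with one orbit of edges. We induct up the hierarchy on a node that contains $\Lambda$. Let $C$ be the stabilizer of an edge, let $A$ and $B$ be those of its endpoints, and let $A^+$ be that of its component.

\smallskip\noindent\emph{Step 1: $\Lambda$ is elementary or lies in a leaf.}
If $C$ is infinite then all the cohomology of this component vanishes. If $A$ and $B$ are elementary then so is $A^+$, since it normalizes the maximal elementary subgroup containing $C$. So the map is an equivalence.

If $C$ is finite then the defect is $1/|C|-1/|A|-1/|B|+1/|A^+|$, where the term for $B$ is omitted if the endpoints lie in one orbit. It vanishes in only two cases. Either the endpoints lie in different orbits and $C$ is $A$ or $B$, so the component is a star. Or the component is a line with finite vertex stabilizers. In both cases it is a tree and the map on $\HH$ is bijective.

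\smallskip
From now on $\Lambda$ acts on the tree $S$ of its node. By induction, the theorem holds for graphs in which the stabilizer of each component fixes a vertex of $S$.

\smallskip\noindent\emph{Step 2: graphs with an equivariant morphism to $S$.}
Here we allow any number of orbits of edges. Suppose that two edges with a common initial vertex have the same image in $S$. They generate an invariant equivalence relation on the edges, and all edges in a class share their initial vertex. Identify the initial halves of the edges in each class. This is a homotopy equivalence that does not change $\HH$, because the new stabilizers fix edges of $S$. The terminal halves now form a subgraph whose component stabilizers fix vertices of $S$. Collapsing it completes a fold. By (i) and induction, we may pass to the folded graph.

Each fold either reduces the number of orbits of edges or enlarges an edge stabilizer within an edge stabilizer of $S$. Ascending chains of subgroups of an elementary group terminate, so we reach an immersion. Its components are subtrees of $S$. If the stabilizer of a component meets a leaf in a non-elementary group, that group fixes a unique vertex of the component. So the map to $\pi_0$ is an equivalence.

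\smallskip\noindent\emph{Step 3: $C$ fixes a vertex $v$ of $S$.}
Replace each vertex $y$ of $\Theta$, equivariantly, by a $\Lambda_y$--cocompact subtree $S_y\subset S$. Arrange that the subtrees at both ends of the given edge contain $v$, and attach the edge there. The resulting graph maps to $\Theta$ by an equivalence. Collapse the original edges, using induction, and apply Step 2.

\smallskip
We may now assume that the stabilizer of each edge $a$ contains a hyperbolic element. It is then virtually cyclic and acts cocompactly on a line $\ell(a)\subset S$. Only finitely many edges have a given line. In Steps 4 and 5 we allow several orbits of such edges.

Choose subtrees $S_y$ as in Step 3. They automatically contain the lines of the edges at $y$. For a vertex or edge $x$ of $S$, let $\Theta_x\subset\Theta$ consist of the vertices $y$ with $x\in S_y$ and the edges $a$ with $x\in\ell(a)$. Let $\Theta_V$ and $\Theta_E$ be the disjoint unions of the $\Theta_x$ over vertices and over edges. These are $\Lambda$--graphs with finite edges. Let $\Psi$ be the graph with vertex set $\pi_0\Theta_V$ and edge set $\pi_0\Theta_E$. It has a morphism to $S$, and $\pi_0\Psi=\pi_0\Theta$.

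Call the end of $a$ at $y$ \emph{anchored} if $\Lambda_y\cap\Lambda_e$ is infinite for every edge $e$ of $\ell(a)$.

\smallskip\noindent\emph{Step 4: every end is anchored.}
Let $\Phi=\bigsqcup_yS_y$. The natural map $\Phi\to\Theta$ is an equivalence, because the edge stabilizers of $\Theta$ have no cohomology. The map $\Phi\to\Psi$ identifies only infinite edges, so it is an equivalence on sets of edges.

Build a graph $\Theta'$ from the vertex set of $\Phi$ as follows. For each edge $e$ of $S$, each endpoint $v$ of $e$, and each component $Y$ of $\Theta_e$ that contains an edge, add a vertex and join it to $v\in S_y$ for every $y\in Y$. The added cells have infinite elementary stabilizers, and $\pi_0\Theta'$ is the vertex set of $\Psi$. So $\df(\Theta)=\df(\Theta')+\df(\Psi)$, and both terms vanish. By induction applied to $\Theta'$, the map $\Phi\to\Psi$ is an equivalence on sets of vertices, and hence is an equivalence. Step 2 applies to $\Psi$, and the theorem follows for $\Theta$.

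\smallskip\noindent\emph{Step 5: every edge has an unanchored end, at which no other end of an edge with the same line is attached.}
The $\Theta_x$ are the fibres over $S$ of the square complex
\[
Y=\bigcup_y\{y\}\times S_y\ \cup\ \bigcup_a a\times\ell(a)\ \subset\ \Theta\times S.
\]
The projection $Y\to\Theta$ is an equivalence. Hence $\kappa(\Theta)=\kappa(\Theta_V)-\kappa(\Theta_E)$, and Lemma \ref{l:defect} gives
\begin{equation}\label{e:fibres}
0=\df(\Theta_V)-\df(\Theta_E)+\df(\Psi)\geq\delta(\Theta_V)-\delta(\Theta_E).
\end{equation}

Let $P_x$ be the orthogonal projection of $\ell^2(\text{edges of }\Theta)$ onto the closure of the cycles of $\Theta_x$. If $v$ is an endpoint of $e$ then $P_e\leq P_v$. Every vertex of a line has valence two, so \eqref{e:trace} gives
\[
\delta(\Theta_V)-\delta(\Theta_E)=\frac12\sum_{(a,e,v)}\frac{\|P_va\|^2-\|P_ea\|^2}{|\Lambda_a\cap\Lambda_e|}.
\]
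The sum is over orbits of triples in which $e$ is an edge of $\ell(a)$ and $v$ is an endpoint of $e$. Each term is non-negative, so by \eqref{e:fibres} each is zero. Thus the vector $u=P_xa$ is independent of $x\in\ell(a)$. It is therefore supported on the edges whose line contains all of $\ell(a)$, and so equals $\ell(a)$.

Let $y$ be the end of $a$ given by the hypothesis, and choose $e\subset\ell(a)$ with $\Lambda_y\cap\Lambda_e$ finite. Then $y$ has finite valence in $\Theta_e$, so the coefficient of $y$ in the boundary vanishes on the closure of the cycles of $\Theta_e$. Applied to $u$, this says that $\|u\|^2=\langle u,a\rangle=0$.

So $\delta(\Theta_E)=0$, and by \eqref{e:fibres} the graphs $\Theta_E$, $\Theta_V$ and $\Psi$ are all neutral. Induction and the Mayer--Vietoris sequence show that $Y\to\Psi$ is an equivalence, and Step 2 applies to $\Psi$.

\smallskip\noindent\emph{Step 6: conclusion.}
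Let $\Theta$ have one orbit of edges, represented by $a$. Let $E\leq\Lambda$ be the stabilizer of $\ell(a)$, and let $\Theta_\ell$ be the finite graph formed by the edges $Ea$. We induct on $[E:C]$.

If both ends of $a$ are anchored, use Step 4. If neither is, use (ii) to replace each component of $\Theta_\ell$, equivariantly, by the cone on its vertex set. Then Step 5 applies.

Suppose that exactly one end $y$ is unanchored. The edges of $\Theta_\ell$ at $y$ are then $C'a$, where $C'=E\cap\Lambda_y$. If $C'=C$, use Step 5. Otherwise use (ii) to join the other endpoints of these edges, with one new edge for each ordered pair. The translates of the new edges form a subgraph to which Step 4 applies, so by (i) we may collapse it. The edges $C'a$ are now parallel, and by (ii) we may replace them by a single edge with stabilizer $C'$. This reduces $[E:C]$.
\end{proof}

\section{Proper quotients}\label{s:quot}

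For a finitely generated subgroup $A$ of a limit group with a resolution, let $J(A)$ be the kernel of the augmentation $\Q[A\sqcup\HH_A]\to\Q$. There are a natural exact sequence
\[
0\to H^0(A,\HH;V)\to V\to\Hom_A(J(A),V)\to H^1(A,\HH;V)\to0
\]
and a natural isomorphism $\Ext^1_A(J(A),V)\cong H^2(A,\HH;V)$.

Given a homomorphism $L\to\Gamma$, put
\[
\beta(L)=\dim\Hom_L\bigl(J(L),\U(\Gamma/\Gamma^m)\bigr).
\]
If $L$ has $n$ generators and $s$ conjugacy classes of leaves, then $J(L)$ has $n+s$ generators. So Theorem \ref{t:leaves} gives
\begin{equation}\label{e:beta}
0\leq\beta(L)\leq n+s=O(n^2).
\end{equation}

\begin{theorem}\label{t:drop}
Let $L$ and $L'$ be $\Gamma$--limit groups with resolutions, and let $f\co L\to L'$ be a proper epimorphism that maps each leaf into a leaf. Let $\rho'\co L'\to\Gamma$ be such that $\rho=\rho'f$ is admissible. Then $\kappa(L')\leq\kappa(L)$. If equality holds then, with respect to $\rho$ and $\rho'$,
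\[
\beta(L')\leq\beta(L)-\frac1{2Nm}.
\]
\end{theorem}

\begin{proof}
For a node $R$ of $L$, let $R'=f(R)$ and $K=R\cap\ker f$. If $R$ is split by a tree $S$, let $\Theta_R=K\backslash S$. This is a connected $R'$--graph, whose stabilizers are the images of those of $S$. Since $\rho$ is admissible, $f$ preserves $\kappa$ on leaves, elementary nodes and edge groups. By Lemmas \ref{l:kappa} and \ref{l:defect} and induction,
\[
\kappa(R')\leq\kappa(\Theta_R)\leq\kappa(R).
\]
This proves the inequality.

Assume that $\kappa(L')=\kappa(L)$. Then every $\Theta_R$ is neutral. By Theorem \ref{t:neutral} and the same induction, for every node the map $\HH_R\to\HH_{R'}$ is onto, and $H^*(R',\HH;V)\to H^*(R,\HH;V)$ is an isomorphism for all acyclic $R'$--modules $V$.

Let $J(R)_K$ denote the coinvariants. There is an exact sequence of $R'$--modules
\[
0\to\NN_R\to J(R)_K\to J(R')\to0 .
\]
For acyclic $V$, the surjection induces a bijection on $\Hom_{R'}(-,V)$. It induces an injection on $\Ext^1_{R'}(-,V)$, because the further composition to $\Ext^1_R(J(R),V)$ is injective. Hence $\Hom_{R'}(\NN_R,V)=0$. By Lemma \ref{l:hull},
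\begin{equation}\label{e:thin}
\text{no non-zero quotient of $\NN_R$ is fixed-point-free.}
\end{equation}

For each flow, the homomorphism $(z_i,\rho)$ makes $L$ act affinely on $M_i$. Each leaf fixes the point of $M_i$ that corresponds to its ordinary vertex. So $z_i$ extends to an equivariant map $L\sqcup\HH_L\to M_i$, and this gives a homomorphism of modules $\zeta_i\co J(L)_{\ker f}\to M_i\otimes\Q$.

\smallskip\noindent\emph{Claim: for some $i$, the module $\zeta_i(\NN_L)$ contains a non-zero vector that lies in a single summand.}

\smallskip
Suppose first that $f$ is not injective on some elementary node $D$. By admissibility it kills some $g\in D^m\smallsetminus D_0$. Then $g-1$ represents an element of $\NN_L$, and Lemma \ref{l:exponent} and \S\ref{ss:twist} show that $z_i(g)$ is as required.

Otherwise, choose a node $R$ on which $f$ is not injective, but whose vertex groups all inject. Then $K$ acts freely on $S$, so $\Theta=\Theta_R$ contains a cycle. Map $R\sqcup\HH_R$ equivariantly to the vertices of $S$, sending each leaf to the vertex it fixes. Taking geodesics gives a map from $J(R)_K$ to the rational $1$--chains of $\Theta$. Let $W$ be the image of $\NN_R$. It contains every cycle, and the boundary of each of its elements is supported on vertices fixed by leaves. The chains on the finite edges form a fixed-point-free module, so by \eqref{e:thin}, $W$ is supported on the infinite edges.

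Suppose that $S$ does not come from a flow. A non-zero vector of $W$ fixed by an element $g$ of infinite order would be supported on edges whose stabilizers lie in $E(g)$. Such an edge has an endpoint that satisfies $(*)$ and is fixed by no leaf. The boundary of the vector is non-zero there, which is impossible. So $W$ is fixed-point-free, contrary to \eqref{e:thin}.

Thus $S$ lies in a flow tree $S_i$. A chain in $W$ has boundary zero at each pivot $w$, so it has a total displacement there. If $w$ meets an infinite edge, let $E_w\leq R'$ be the maximal elementary subgroup containing its stabilizer. The summand in which the displacement lies is the one preserved by the image of that edge group, so it depends only on $E_w$. Let $M$ be the direct sum, over the distinct groups $E_w$, of copies of the corresponding rational summands. Adding displacements gives maps of $R'$--modules
\[
\NN_R\to W\to M\to M_i\otimes\Q .
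\]
Since $\theta_i$ and $\pi_i$ are conjugate on $R$, the composition agrees with $\NN_R\to\NN_L\to M_i\otimes\Q$, up to multiplication by an element of $\Gamma$. (The choice of base vertex does not affect the map on $\NN_R$.)

We show that $W\to M$ is not zero. Take an embedded cycle in $\Theta$; its edges are infinite. If its pivots have pairwise distinct groups $E_w$, then its image is non-zero. Otherwise let $\gamma$ be a shortest arc of the cycle that joins two pivots with the same group $E$. By $(*)$, there is a pivot in the interior of $\gamma$. The interior pivots have groups that are distinct from each other and from $E$, so their displacements sum to a non-zero vector $u\in M$ with no component at $E$. Choose non-trivial $c,c'\in E^m$ that fix the two end edges of $\gamma$ respectively. They commute, so $(1-c)(1-c')\gamma$ is a cycle. Away from the component at $E$, its image is $(1-c)(1-c')u$. This is non-zero, because $c$ and $c'$ have infinite orbits on the maximal elementary subgroups other than $E$.

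By \eqref{e:thin}, the image of $W$ in $M$ contains a non-zero vector fixed by some $g$ of infinite order. This vector lies in the component at $E(g)$, which proves the claim.

\smallskip
Translate the vector $t$ of the claim into the base summand, and put $V=\U(\Gamma/\Gamma^m)$. Let $V_\epsilon\subset V$ consist of the vectors on which $E_i$ acts by its sign. Since $\Gamma^m$ is torsion-free, the sign descends to the image of $E_i$, which has order at most $2Nm$. So $\dim V_\epsilon\geq1/2Nm$.

Every linear map $\Q^k\to V_\epsilon$ extends to a $\Gamma$--map $h\co M_i\otimes\Q\to V$, and $h\zeta_i\in\Hom_L(J(L),V)$. Evaluation at an element of $\NN_L$ that maps to $t$ is therefore a map $\Hom_L(J(L),V)\to V$ whose image contains $V_\epsilon$. Its kernel contains $\Hom_{L'}(J(L'),V)$. The inequality for $\beta$ follows.
\end{proof}

\section{Rank and growth}\label{s:proofs}

\begin{proof}[Proof of Theorem \ref{t:main}]
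Suppose that the $r$th derivative of $X_n(\Gamma)$ is not empty. Choose a rooted tree of points of $X_n(\Gamma)$, of depth $r$, in which each point of depth less than $r$ is the limit of a sequence of children different from itself. By Theorem \ref{t:noeth}, we may assume that the children define proper quotients. Choose a family for each group at depth $r$. Give each other group the limit of the families of its children along a fixed non-principal ultrafilter on $\mathbb N$.

We select a branch
\[
L_0\to L_1\to\cdots\to L_r
\]
together with resolutions. Let $L_0$ be the root, with any resolution for its family. Suppose that $L_0,\dots,L_j$ have been chosen so that almost every member of the family of $L_j$ is admissible for all of them. Then the same is true of the family of almost every child of $L_j$. Let $L_{j+1}$ be such a child. The images of the leaves of $L_j$ are bounded for its family. By Proposition \ref{p:res}(4), it has a resolution in which they lie in leaves.

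Finally, choose $\rho'\co L_r\to\Gamma$ whose composition with each $L_j\to L_r$ is admissible. Theorem \ref{t:drop} applies to every step. The numbers $\kappa(L_j)$ do not increase, and by Lemma \ref{l:kappa} they take $O(n)$ values. While $\kappa$ is constant, $\beta$ drops by at least $1/2Nm$ at each step. By \eqref{e:beta} this lasts for $O(n^2)$ steps. So $r=O(n^3)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:strict}]
By Theorem \ref{t:noeth}, the space of $\Gamma$--limit quotients of $L$ is a neighbourhood of any point that represents $L$. So the Cantor--Bendixson rank of that point depends only on the isomorphism type of $L$. If $L\to L'$ is proper and strict, then $L$ is a limit of proper quotients isomorphic to $L'$, and so has greater rank.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:growth}]
Let $Y_n\subset X_n(\Gamma)$ consist of the non-elementary groups, and let $e\co Y_n\to\mathbb R$ be the growth rate. The set $Y_n$ is compact by Theorem \ref{t:noeth}, and subgroups of $\Gamma$ are dense in it. Fujiwara and Sela prove that the growth rates of a convergent sequence of marked non-elementary subgroups of $\Gamma$ converge to the growth rate of the limit \cite[Proposition 2.3 and \S5]{FS}. By a diagonal argument, $e$ is continuous.

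Every point of $Y_n$ is a local maximum of $e$, because nearby groups are quotients. So the compact set $e(Y_n)$ is well-ordered. Its $r$th derivative lies in the image of the $r$th derivative of $Y_n$, as for any continuous image of a compact space. By Theorem \ref{t:main}, $e(Y_n)$ has order type less than $\omega^\omega$.

The growth rate of a non-elementary subgroup of $\Gamma$ is at least a positive constant times the size of the generating set \cite{AL}, and this passes to limit groups. So every bounded subset of $\xi(L)$ lies in some $e(Y_n)$. Thus $\xi(L)$ is well-ordered, of order type at most $\omega^\omega$.

For $L=\Gamma$ the reverse inequality is \cite[Proposition 4.3]{FS}; we adapt its idea to the general case. The hierarchy shows that $L$ either embeds in $\Gamma$ or acts acylindrically on a tree without a fixed point. So $L$ is acylindrically hyperbolic. Let $F$ be its maximal finite normal subgroup, and put $L_j=L*_F(F\times F_j)$, so that $L_j/F=(L/F)*F_j$.

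The group $L_{j-1}/F$ is acylindrically hyperbolic and has no non-trivial finite normal subgroup. By \cite{HO}, any finite set of non-trivial elements of $(L_{j-1}/F)*\Z$ survives under some retraction onto $L_{j-1}/F$. Consider the retractions $L_j\to L_{j-1}$ that send the last free generator to an $|\mathrm{Aut}(F)|$th power. It follows that some sequence of them converges to $L_j$. In particular, each $L_j$ is a $\Gamma$--limit group.

A non-trivial free product other than the infinite dihedral group has strictly larger growth rate than each of its proper quotients, for any generating set \cite{Sa}. Finite normal subgroups do not affect growth rates. By continuity, every element of $\xi(L_j)$ is therefore a limit of strictly smaller elements of $\xi(L_{j-1})$. So every finite derivative of the closure of $\xi(L)$ is non-empty, and the order type is at least $\omega^\omega$.
\end{proof}

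\end{document}
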